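\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\oo}{\mathfrak o}
\newcommand{\B}{\mathfrak B}
\newcommand{\E}{\mathcal E}
\newcommand{\Sw}{\mathcal S}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathbb A}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ext}{\operatorname{Ext}}

\title[Non-vanishing and multiplicity one]{Non-vanishing and multiplicity one theorems for Hecke eigenvectors on curves over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
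Let $X$ be a curve with good reduction over a non-archimedean local field and let $G$ be a split semisimple group. To each unramified cuspidal eigenform on the special fibre, Braverman and Kazhdan attach a Hecke eigenvector in the Schwartz space of the stack of $G$-bundles on $X$. They left open whether this vector is non-zero. We prove that it is. More generally, we show that the cuspidal functions over all the finite quotients of the ring of integers embed simultaneously in the Schwartz space. We also prove a multiplicity one theorem in rank two. For any curve with marked points over a $p$-adic field, a Hecke eigendistribution on the projectivized parabolic bundles of rank two is determined up to a scalar by its eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a non-archimedean local field with valuation ring $\oo$, uniformizer $\varpi$ and residue field $k$ of order $q$. We put $\oo_\ell=\oo/\varpi^\ell\oo$. Let $X$ be a smooth projective curve over $\oo$ with geometrically connected fibres of genus $g$, and let $G$ be a split connected semisimple group. Write $\B$ for the stack of $G$-bundles on $X$ and $\omega$ for its canonical bundle. For $\kappa\in\mathbb C$ there is a Schwartz space $\Sw_\kappa$ of sections of $|\omega|^\kappa$ on $\B(F)$, recalled in Section~\ref{sec:models}. The space $\Sw_{1/2}$ carries commuting Hecke operators, whose spectrum is the subject of the non-archimedean analytic Langlands correspondence \cite{Ko,EFK1,BK1}. We consider two questions about this spectrum. Do the classical cusp forms occur in it? Is an eigendistribution determined by its eigenvalues?

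Let $C_\ell$ be the space of finitely supported functions on $\B(\oo_\ell)$, and let $C=\bigcup_\ell C_\ell$, viewed as a space of functions on $\B(\oo)$. Passage to the generic fibre gives a map $E_\kappa:C\to\Sw_\kappa$. This map need not be injective, because a bundle on $X_F$ can have many integral models. Braverman and Kazhdan showed that $E_{1/2}$ takes cuspidal eigenforms in $C_1$ to Hecke eigenvectors, and noted that they could not prove these vectors to be non-zero \cite[\S1.2]{BK1}. Hecke operators over $\oo_\ell$ were then studied in \cite{BKPW}, cuspidal functions over such rings in \cite{BKP1,Wo}, and the spaces $\Sw_\kappa$ in rank two in \cite{BKP2,KP}. To our knowledge the non-vanishing has remained open, even for $\PGL_2$.

Let $K_\ell$, $\A_\ell$ and $\mathbb O_\ell$ be the rings of rational functions, adeles and integral adeles of $X_{\oo_\ell}$. Every $G$-bundle on $X_k$ is generically trivial, so
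\[
\B(\oo_\ell)=G(K_\ell)\backslash G(\A_\ell)/G(\mathbb O_\ell).
\]
For the unipotent radical $N$ of a standard parabolic subgroup, let $N_\ell(\A)$ be the kernel of $N(\A_\ell)\to N(\A_{\ell-1})$, and define $N_\ell(K)$ in the same way. For $\ell=1$ these are the full groups.

\begin{definition}[Cuspidal functions]
A function $f\in C_\ell$ is cuspidal of level $\ell$ if
\[
\int_{N_\ell(K)\backslash N_\ell(\A)}f(nh)\,dn=0
\]
for every $h\in G(\A_\ell)$ and every proper standard parabolic subgroup. The space of these functions is denoted by $C_\ell^{\rm cusp}$.
\end{definition}

For $\ell=1$ this is the usual notion. For $\ell\geq2$ it is the strong form of cuspidality, compare \cite{BKP1}. In type $A$ it asks that a characteristic polynomial be irreducible, as for the cuspidal representations of $\GL_n(\oo_\ell)$ in \cite{PS}, see Section~\ref{sec:examples}. We integrate $u\in C_\ell$ over $\B(\oo)$ by
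\[
\int u=q^{-\ell\dim\B}\sum_{\E\in\B(\oo_\ell)}\frac{u(\E)}{|\mathrm{Aut}\,\E|},
\]
where $\dim\B=(g-1)\dim G$. Since $\B$ is smooth, this does not depend on $\ell$. Our first result holds in every characteristic.

\begin{theorem}\label{thm:existence}
Let $\kappa\in\mathbb C$, $\ell\geq1$ and $f\in C_\ell^{\rm cusp}$. There is a linear form $\Phi_f$ on $\Sw_\kappa$ such that
\[
\Phi_f(E_\kappa u)=\int fu\qquad\text{for all }u\in C_\ell.
\]
The map $E_\kappa$ is injective on $\bigoplus_{\ell\geq1}C_\ell^{\rm cusp}$.
\end{theorem}

We prove this in Section~\ref{sec:construction}. The first part of the following corollary answers the question of Braverman and Kazhdan. The second part is conditional.

\begin{corollary}\label{cor:eigen}
\begin{enumerate}
\item If $f\in C_1$ is a non-zero cuspidal Hecke eigenform, then $E_{1/2}f$ is a non-zero eigenvector of the Hecke operators at all points of $X(F)$.
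\item Let $g\geq2$. Assume that Schwartz half-densities converge absolutely on the very stable locus and are square integrable, as predicted in \cite[Conjecture~3.5]{BK1}. Then, up to the normalization of measures, $E_{1/2}$ maps $\bigoplus_\ell C_\ell^{\rm cusp}$ isometrically into $L^2(\B(F))$.
\end{enumerate}
\end{corollary}

For the second question we need no integral model. Let $F$ have characteristic zero, let $X$ be any smooth projective geometrically connected curve over $F$, and let $S\subset X(F)$ be a finite set. Consider the stack of $\PGL_2$-bundles with Borel reductions at $S$, and let $\Omega$ be the open set of its $F$-points which come from vector bundles. Each closed point $x\notin S$ gives a Hecke operator $T_x$ on the Schwartz space $\Sw(\Omega)$ of half-densities.

\begin{theorem}\label{thm:uniqueness}
For any complex numbers $a(x)$ indexed by the closed points $x\notin S$, the space of linear forms $\Phi$ on $\Sw(\Omega)$ satisfying $\Phi\circ T_x=a(x)\Phi$ for all $x$ has dimension at most one.
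\end{theorem}

The proof is given in Section~\ref{sec:uniqueness}. For cusp forms on $\GL_n$ over a global field, the corresponding statement is the classical multiplicity one theorem \cite{Sh}. For curves over $\mathbb C$, the multiplicity one statements of \cite{EFK1,EFK2} come from differential equations, which have no counterpart here. Over a non-archimedean field we know of no earlier result of this kind, apart from explicit computations for few points on $\mathbb P^1$ \cite{Ko,EFK2}.

Our plan has a parallel in the work of Patel and Singla \cite{PS} on Gelfand--Graev representations of $\GL_n(\oo_\ell)$, which extends ideas of Hill \cite{Hi}. They face a Mackey sum over double cosets which have no known classification. They pass to a congruence subgroup, compute only the term of the identity coset, and dispose of all the others without describing them. Our form $\Phi_f$ is also a Mackey sum. It is indexed by the relative positions of two models of one bundle, which are double cosets over two-dimensional local rings. We too keep only the identity term, and we treat the others on the last congruence layer $N_\ell$.

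The dimension count which finishes the argument in \cite{PS} is not available in $\Sw_\kappa$. We replace it by an averaging argument, suggested by the treatment of cuspidal Eisenstein series on loop groups in \cite{BK2,GMP}. In Theorem~\ref{thm:uniqueness}, again as in \cite{PS}, uniqueness is deduced from the existence of a non-zero Whittaker coefficient. The Fourier transform used there is that of Drinfeld \cite{Dr}. Over $\mathbb C$ it is known as separation of variables, see \cite{AT}.

\subsection{Notations}
Absolute values on local fields are normalized by Haar measure. We write $\one_Z$ for the indicator of a set or condition $Z$, and $X^{(m)}$ for the $m$-th symmetric power of $X$. The relative canonical bundle of a smooth morphism $\pi$ is $\omega_\pi$. A distribution is any linear form on a Schwartz space.

\section{Schwartz spaces and integral models}\label{sec:models}

We first recall the definitions from \cite[\S6]{GK} and \cite[\S2]{BK1}. Each stack $\Y$ which we use is an increasing union of open substacks $[Y/H]$, where $Y$ is a smooth scheme of finite type and $H$ is a general linear group. Let $\mathcal L$ be a product of complex powers of absolute values of line bundles, and let $\Omega\subset\Y(F)$ be open. Take the locally constant compactly supported sections of $\mathcal L$ on the preimage of $\Omega$ in $Y(F)$, and pass to $H(F)$-coinvariants. The direct limit of these spaces is $\Sw(\Omega,\mathcal L)$. We use the following properties.

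\medskip\noindent{\bf S.1} The space does not depend on the presentations. Indeed, any two are dominated by a third which is a torsor over each under a general linear group.

\medskip\noindent{\bf S.2} Let $\pi:\Y'\to\Y$ be smooth and representable. Schwartz sections of $\pi^*\mathcal L\otimes|\omega_\pi|$ are called test sections, and integration along the fibres gives a map $\pi_!$ from test sections to $\Sw(\Y(F),\mathcal L)$. It commutes with restriction to closed substacks of $\Y$. Its image contains every element supported on $\pi(\Y'(F))$. Its transpose is the pullback of distributions.

\medskip\noindent{\bf S.3} Suppose that $(\pi,v):Y'\to\Y\times B$ is smooth, where $B$ is a smooth variety, and let $\sigma$ be a test section. Then $b\mapsto\pi_!(\sigma|_{v=b})$ is locally constant on $B(F)$, after division by a smooth positive measure on $B(F)$. To see this, represent $(\pi,v)_!\sigma$ by a locally constant compactly supported section on $Y(F)\times B(F)$.

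\medskip
We put $\Sw_\kappa=\Sw(\B(F),|\omega|^\kappa)$. For $\E\in\B(\oo)$, let $\omega_\E$ be a generator of the $\oo$-module $\det R\Gamma(X,\ad\E)$, which is the fibre of $\omega$. If $u\in C$ is supported on an open substack $\U=[Y/H]$ of finite type over $\oo$, then $E_\kappa u$ is the class of $\one_{Y(\oo)}\,u(\E)|\omega_\E|^\kappa$. Here $H(\oo)$ is given volume one.

A \emph{model} of a bundle on $X_F$ is a bundle on $X$ together with an identification of its generic fibre with the given one. We write $\sum_{\E\sim\E'}$ for a sum over the isomorphism classes of models of $\E'_F$. Fix a self-dual representation which embeds $G$ as a closed subgroup of a special linear group over $\oo$. For two models, let $\dist(\E,\E')$ be the least $c\geq0$ such that $\varpi^c$ times the identification extends to a map of the associated vector bundles. This is a metric on the set of models.

Let $x$ be a closed point of $X_k$. Lift it to a closed subscheme $\tilde x\subset X$ which is \'etale over $\oo$. The complete local ring of $X$ at $x$ is $O_x=\oo_x[[z]]$, where $z$ is an equation of $\tilde x$. Put $R_x=O_x[1/z]$. An automorphism $h$ of $\E$ over $R_x$ defines a \emph{reglued} bundle $\E^h$, which equals $\E$ away from $\tilde x$. We say that $h$ has \emph{depth} $m$ on $\E$ if $h\equiv1\pmod{\varpi^m}$.

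If $h$ also preserves a second model $\E_2$ over $R_x$, then $\E^h$ and $\E_2^h$ are again models of one bundle, at the same distance. If $h$ has depth $m$ on $\E$ and $\dist(\E,\E_2)\leq c\leq m/2$, then $h$ has depth $m-2c$ on $\E_2$.

\begin{lemma}\label{lem:compact}
Let $\U=[Y/H]$. The pairs of models in $\U(\oo)$ at distance at most $c$ correspond to the $H(\oo)^2$-orbits on a compact set
\[
P_c\subset\{(y,\gamma)\in Y(\oo)\times H(F):\gamma y\in Y(\oo)\}.
\]
A locally constant invariant function on $P_c$ is unchanged by every regluing of sufficiently large depth.
\end{lemma}

\begin{proof}
Over $F$, the scheme $Y\times H$ classifies two points of $Y$ with an isomorphism of their bundles. This gives the correspondence. Let $Z\to Y\times Y$ be the scheme of homomorphisms between the associated vector bundles. It is of finite type over $\oo$, and multiplication by $\varpi^c$ identifies $P_c$ with a closed subset of $Z(\oo)$. So $P_c$ is compact.

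A locally constant function on $P_c$ factors through $Z(\oo_m)$ for some $m$. If it is invariant, it depends only on the isomorphism class modulo $\varpi^m$ of the two bundles with their homomorphism. A regluing of depth $m+2c$ preserves this class.
\end{proof}

\begin{lemma}\label{lem:clopen}
The bundles on $X_F$ which have a model form an open and closed subset of $\B(F)$.
\end{lemma}

\begin{proof}
Let $\widehat O$ be the complete local ring of $X$ at the generic point of $X_k$, and let $\widehat K$ be its fraction field. On a regular scheme of dimension two, $G$-bundles extend across closed points of codimension two \cite[Th\'eor\`eme~6.13]{CS}. By gluing, a bundle on $X_F$ therefore has a model if and only if its class in $H^1(\widehat K,G)$ comes from $H^1(\widehat O,G)$. This class is locally constant in families, because isomorphism schemes of torsors are smooth and smooth maps are open on $\widehat K$-points.
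\end{proof}

Next, we describe the relations in $\Sw_\kappa$.

\begin{lemma}\label{lem:relations}
Suppose that $u\in C$ and $E_\kappa u=0$. Then there are $\U$, $c$ and a locally constant invariant function $v$ on $P_c$ such that, with $v$ extended by zero to all pairs,
\begin{equation}\label{eq:relation}
u(\E_1)|\omega_{\E_1}|^\kappa=\sum_{\E_2\sim\E_1}\Bigl(v(\E_1,\E_2)|\omega_{\E_1}|^\kappa-v(\E_2,\E_1)|\omega_{\E_2}|^\kappa\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
In some presentation, the section representing $E_\kappa u$ is a finite sum of sections $\sigma-\gamma\sigma$ with $\gamma\in H(F)$. By Lemma~\ref{lem:clopen}, we may assume that all bundles in their supports have models. The image $\Omega_0$ of these supports in $\B(F)$ is open and quasi-compact. So we may enlarge $\U=[Y/H]$ until the preimage of $\Omega_0$ lies in $H(F)Y(\oo)$. By {\bf S.1}, our section is then zero in the coinvariants of the sections on $H(F)Y(\oo)$.

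Every such section can be cut into finitely many pieces and translated into $Y(\oo)$. Two ways of doing so differ by a sum of terms $\sigma-\gamma_0\sigma$, with $\sigma$ supported in $Y(\oo)\cap\gamma_0^{-1}Y(\oo)$. Hence our section is a sum of terms of this kind.

For one such term, average $\sigma(y)\one_{H(\oo)\gamma_0}(\gamma)$ over the action $(y,\gamma)\mapsto(hy,\gamma h^{-1})$ of $H(\oo)$, and call the result $\tilde v(y,\gamma)$. As $\gamma$ runs over $H(\oo)\backslash H(F)$, the sums $\sum_\gamma\tilde v(y,\gamma)$ and $\sum_\gamma\tilde v(\gamma y,\gamma^{-1})$ are the $H(\oo)$-averages of $\sigma$ and $\gamma_0\sigma$. Since $u$ is $H(\oo)$-invariant, the sum of the functions $\tilde v/|\omega_{\E_1}|^\kappa$ has the required property.
\end{proof}

Let $\E'$ and $\E$ be models of one bundle. Both are trivial over $\widehat O$. By the Cartan decomposition, there is a unique dominant coweight $\lambda$ such that $\tau\varpi^{-\lambda}$ trivializes $\E$ over $\widehat O$ for some trivialization $\tau$ of $\E'$. We call $\lambda$ the \emph{position} of $(\E',\E)$, and we call such a $\tau$ \emph{adapted}. The distance depends only on $\lambda$, and only finitely many $\lambda$ have a given distance. The models are equal exactly when $\lambda=0$.

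A closed point $x$ is \emph{good} for the pair if there is an adapted trivialization over $O_x$. We shall need no information about the other points.

\begin{lemma}\label{lem:good}
All but finitely many closed points are good for a given pair.
\end{lemma}

\begin{proof}
Trivialize both bundles over the $\varpi$-adic completion $A$ of the ring of an affine open set meeting $X_k$. The identification is an element $h=h_1\varpi^{-\lambda}h_2$ of $G(A[1/\varpi])$, with $h_i\in G(\widehat O)$. After shrinking the open set, choose $h_1'\in G(A)$ congruent to $h_1$ modulo a high power of $\varpi$. Then $\varpi^\lambda h_1'^{-1}h$ lies in $G(\widehat O)\cap G(A[1/\varpi])=G(A)$. So all closed points of $X_k$ in this open set are good.
\end{proof}

\section{Construction of distributions from cuspidal functions}\label{sec:construction}

Fix $f\in C_\ell^{\rm cusp}$ and $\kappa\in\mathbb C$. For two models, put $\Delta(\E',\E)=|\omega_\E/\omega_{\E'}|$. The following lemma removes the non-identity terms of the Mackey sum.

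\begin{lemma}\label{lem:vanishing}
Let $\lambda$ be dominant and let $\alpha$ be a simple root with $\langle\alpha,\lambda\rangle\geq1$. Let $\varphi$ be a bounded measurable function on the pairs $(\E',\E)$ in position $\lambda$, which vanishes unless $\E$ lies in a fixed open substack of finite type. Suppose that $\varphi$ is unchanged by every regluing of the pair which has depth $\ell-1+\langle\alpha,\lambda\rangle$ on $\E$. Then
\[
\int f(\E')\sum_{\E\sim\E'}\varphi(\E',\E)\,\Delta(\E',\E)^\kappa\,d\E'=0.
\]
\end{lemma}

\begin{proof}
The integral converges absolutely by Lemma~\ref{lem:compact}. Enumerate the closed points of $X_k$. By Lemma~\ref{lem:good}, it suffices to treat the set $\mathcal W$ of pairs whose first good point is a given point $x$.

Let $P$ be the maximal standard parabolic subgroup attached to $\alpha$, with unipotent radical $N$. Let $\mu$ be a strictly dominant coweight. For $j\geq0$ define the compact group
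\[
N^j=z^{-j\mu}\,\{n\in N(O_x):n\equiv1\bmod\varpi^{\ell-1}\}\,z^{j\mu}.
\]
Given an adapted trivialization $\tau$ over $O_x$ and $n\in N^j$, reglue both models by $\tau n\tau^{-1}$. On $\E$ this is the element $\varpi^\lambda n\varpi^{-\lambda}$, which has depth $\ell-1+\langle\alpha,\lambda\rangle$. The trivialization $\tau n$ is adapted for the new pair, and nothing changes at the other closed points. So the operation preserves $\mathcal W$ and $\varphi$.

\medskip\noindent{\bf V.1} \emph{The operation preserves $\Delta$.} Choose $c$ with $\varpi^c\ad\E\subset\ad\E'$, and let $\mathcal Q$ be the quotient sheaf. The number $\Delta$ is determined by $c$ and the Euler characteristic of $\mathcal Q$, computed with lengths of $\oo$-modules. The sheaf $\mathcal Q$ is reglued by the automorphism $n$ of the locally compact group $\mathcal Q\otimes R_x$. This changes the Euler characteristic by the logarithm of the modulus of that automorphism. The automorphism has finite order, because $n$ is unipotent and $\mathcal Q$ is killed by a power of $\varpi$. Its modulus is therefore one.

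\medskip\noindent{\bf V.2} \emph{For a given pair and all large $j$, the $N^j$-average of $f$ vanishes for every adapted $\tau$.} Use an adapted trivialization over $\widehat O$, and $\tau$ at $x$, to represent $\E'$ modulo $\varpi^\ell$ by $h\in G(\A_\ell)$. The transition element at $x$ remains integral after conjugation by $\varpi^\lambda$. Hence its reduction modulo $\varpi$ lies in $P$, and $h_x$ normalizes the component of $N_\ell(\A)$ at $x$. The average of $f(hn)$ over $N^j$ thus equals the average of $f(nh)$ over the compact open subgroup
\[
M_j=h_xN^jh_x^{-1}\times\prod_{x'\neq x}\bigl(N_\ell(\A)\cap h_{x'}G(O_{x'}/\varpi^\ell)h_{x'}^{-1}\bigr)
\]
of $N_\ell(\A)$, where $N^j$ is taken modulo $\varpi^\ell$.

The first factors exhaust the component at $x$. By strong approximation and compactness of the adelic quotient, $N_\ell(K)M_j=N_\ell(\A)$ for large $j$. This holds uniformly in $\tau$, since $h_x$ varies in a compact set. The average is then a constant term of $f$, which is zero.

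\medskip\noindent{\bf V.3} \emph{Construction of an invariant measure.} Let $\widetilde\B$ be the set of bundles $\E'\in\B(\oo)$ with an arbitrary trivialization over $O_x$. It carries the measure obtained from that of $\B(\oo)$ and the Haar measure of $G(O_x)$. Regluing by $N^j$ preserves this measure, because modulo each $\varpi^m$ it is a right translation on the adelic quotient.

Adapted trivializations form a set of measure zero, so we thicken it. They are a torsor under $\Gamma=G(O_x)\cap\varpi^{-\lambda}G(O_x)\varpi^\lambda$. Put
\[
J=z^{-j\mu}\ker\bigl(G(O_x)\to G(O_x/z^r)\bigr)z^{j\mu},
\]
with $r$ so large that $J\subset G(O_x)$. The group $N^j$ normalizes $J$. The set $\Gamma J$ has positive measure in $G(O_x)$, since it contains all elements congruent to $1$ modulo $(\varpi^b,z^b)$ for large $b$.

Let $\widetilde{\mathcal W}$ be the set of triples $(\E',\tau\iota,\E)$ with $(\E',\E)\in\mathcal W$, $\tau$ adapted and $\iota\in J$. Let $n\in N^j$ act by regluing through $\tau$ and replacing $\tau\iota$ by $\tau\iota n$. We check that this is well defined. Another choice of $\tau$ is $\tau\gamma$ with $\gamma\in\Gamma\cap J$, and $\tau\gamma n=\tau n\gamma'$ with $\gamma'=n^{-1}\gamma n\in J$. The element $\varpi^\lambda\gamma'\varpi^{-\lambda}$ lies in
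\[
G(R_x)\cap G(O_x[1/\varpi])=G(O_x).
\]
So $\gamma'\in\Gamma$, and both choices give the same pair.

The map $\widetilde{\mathcal W}\to\widetilde\B$ is equivariant and has countable fibres. Counting along the fibres therefore gives an $N^j$-invariant measure on $\widetilde{\mathcal W}$. Its image on $\mathcal W$ is $\mathrm{vol}(\Gamma J)$ times the measure $\int\sum_{\E\sim\E'}$.

\medskip\noindent{\bf V.4} The subset of $\widetilde{\mathcal W}$ on which the $N^j$-average of $f$ vanishes is $N^j$-invariant. By {\bf V.1} and {\bf V.3}, the integral of $f\varphi\Delta^\kappa$ over this subset is zero. In other words,
\[
\int_{\mathcal W}f\varphi\Delta^\kappa\,p_j=0,
\]
where $p_j\in[0,1]$ is the proportion of each fibre which lies in the subset. By {\bf V.2}, $p_j$ is eventually $1$ at each point. The lemma follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}
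For $u\in C$ and $R\geq0$, put
\[
B_R(u)=\int f(\E')\sum_{\substack{\E\sim\E'\\ \dist(\E',\E)\leq R}}u(\E)\,\Delta(\E',\E)^\kappa\,d\E'.
\]
Let $u\in C_m$, and apply Lemma~\ref{lem:vanishing} with $\varphi(\E',\E)=u(\E)$. It shows that a position $\lambda\neq0$ contributes nothing as soon as $\ell-1+\max_\alpha\langle\alpha,\lambda\rangle\geq m$. Hence $B_R(u)$ has a constant value $B(u)$ for large $R$. If $u\in C_\ell$, only $\lambda=0$ contributes, and $B(u)=\int fu$.

We now show that $B(u)=0$ when $E_\kappa u=0$. Substituting \eqref{eq:relation} gives
\[
B_R(u)=\int f(\E')\sum_{\E_1\sim\E'}\varphi_R(\E',\E_1)\,\Delta(\E',\E_1)^\kappa\,d\E',
\]
where
\[
\varphi_R(\E',\E_1)=\sum_{\E_2\sim\E_1}v(\E_1,\E_2)\bigl(\one_{\dist(\E',\E_1)\leq R}-\one_{\dist(\E',\E_2)\leq R}\bigr).
\]
The function $\varphi_R$ is bounded. It vanishes unless $\E_1\in\U(\oo)$ and $|\dist(\E',\E_1)-R|\leq c$.

A regluing of large depth on $\E_1$ gives a bijection between the models within distance $c$ of the old and the new $\E_1$. It preserves all distances, and it preserves $v$ by Lemma~\ref{lem:compact}. Thus $\varphi_R$ is invariant under regluings of a depth which does not depend on $R$. For large $R$, Lemma~\ref{lem:vanishing} applies to every position in the support of $\varphi_R$, and $B_R(u)=0$.

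So $B$ factors through $E_\kappa(C)$, and any extension to $\Sw_\kappa$ can be taken as $\Phi_f$.

Finally, $C_\ell^{\rm cusp}$ is orthogonal to $C_{\ell-1}$ for $\ell\geq2$. Indeed, the average of $f$ over a fibre of $\B(\oo_\ell)\to\B(\oo_{\ell-1})$ is an average of constant terms. Suppose that $u=f_1+\dots+f_\ell$ with $f_i\in C_i^{\rm cusp}$ and $E_\kappa u=0$. Then
\[
0=\Phi_{\bar f_\ell}(E_\kappa u)=\int|f_\ell|^2.
\]
By induction all the $f_i$ vanish. \qed

\subsection{Proof of Corollary~\ref{cor:eigen}}
Let $T$ be a Hecke operator at $x\in X(F)$. By \cite[\S5]{BK1} and \cite{BKPW}, there is an element $t$ of the spherical Hecke algebra at the reduction of $x$ such that $TE_{1/2}=E_{1/2}t$ on $C_1$. So (1) follows from the injectivity of $E_{1/2}$.

On the very stable locus, $E_{1/2}u$ is the half-density $\sum_\E u(\E)|\omega_\E|^{1/2}$, summed over models. Apply the assumption of (2) to $|f|$ and $|u|$. It shows that the sum and integral defining $B_R(u)$ converge absolutely without truncation, and that the result is $\int E_{1/2}f\cdot E_{1/2}u$. This integral therefore equals $B(u)$, which is $\int fu$ for $u\in C_\ell$. \qed

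\section{Uniqueness of Hecke eigendistributions}\label{sec:uniqueness}

In this section $F$, $X$, $S$ and $\Omega$ are as in Theorem~\ref{thm:uniqueness}. Now $\B$ denotes the stack of rank two bundles $V$, up to twist, with a line in $V_t$ for each $t\in S$.

We recall the Hecke operators, see \cite[\S1.2]{EFK1}. Let $\mathcal H$ be the stack of inclusions $V\subset V^+$ whose quotient $\mathcal T$ has length $e$ and is supported away from $S$. It has smooth maps $p,p^+$ to $\B$, given by $V$ and $V^+$, and a map to $X^{(e)}$, given by the divisor $D$ of $\mathcal T$. The relative tangent spaces of $p^+$ and $p$ are $\mathrm{Hom}(V,\mathcal T)$ and $\mathrm{Hom}(V^+,\mathcal T\otimes\omega_X)^*$. The product of their determinants is the norm along $D$ of $\mathcal O(D)\otimes\omega_X^{-2}$. Hence
\[
\omega_{\mathcal H}^2\otimes p^*\omega^{-1}\otimes p^{+*}\omega^{-1}
\]
is pulled back from $X^{(e)}$. Let $\theta$ be a generator, chosen locally on $X^{(e)}$.

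For reduced $D$, the operator $T_D$ is pullback by $p$ to the fibre $\mathcal H_D$, followed by multiplication by $|\theta|^{1/2}$ and by $p^+_!$. It is defined up to a positive scalar, and up to a scalar it is the product of the $T_x$ for $x\in D$.

Let $\Phi$ be an eigendistribution with eigenvalues $a(x)$. For a closed point $x$ with residue field $F_x$, we regard the points of $X(F_x)$ near $x$ as closed points, and we identify them with elements of $F_x$ by a local coordinate $z$. If $\Phi\neq0$, then $a$ is locally constant by {\bf S.3}.

\begin{lemma}\label{lem:nonzero}
If $a(x)=0$ for all $x$, then $\Phi=0$.
\end{lemma}

\begin{proof}
Fix $x\notin S$ and a coordinate $z$ vanishing at $x$. For small $\delta\in F_x$, the equation $z^2=\delta$ defines a divisor $D_\delta$ near $2x$, which is reduced for $\delta\neq0$. Over these divisors, the map $(p^+,\delta)$ is smooth except on the locus $V=V^+(-x)$, where $p=p^+$. Near that locus we can write $V=(z-A)V^+$ with $A\in\mathfrak{sl}_2(F_x)$, and then $\delta=-\det A$.

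Let $\rho(\delta)$ be the density of the image under $-\det$ of the Haar measure on the integral matrices in $\mathfrak{sl}_2(F_x)$. A smaller lattice gives the same density up to a locally constant function. By {\bf S.2} and {\bf S.3}, for $\sigma\in\Sw(\Omega)$ and small $\delta\neq0$ we have
\[
T_{D_\delta}\sigma=\sigma_0+\rho(\delta)\,c\sigma.
\]
Here $\sigma_0$ does not depend on $\delta$, and $c$ is a positive locally constant function on $\Omega$.

The Fourier transform of $\rho$ is the Gauss integral of a ternary quadratic form. It has size $|t|^{-3/2}$ at large $t$, so its support is not compact. Thus $\rho$ is not constant on any punctured neighbourhood of $0$. Since $\Phi(T_{D_\delta}\sigma)=0$, we get $\Phi(c\sigma)=0$ for every $\sigma$.
\end{proof}

\subsection{Whittaker coefficients}
Put $m_0=4g+|S|$. For $m\geq m_0$, let $d=m-2g+2-|S|$. Let $\Y_m$ be the vector bundle with fibre $\Ext^1(L,\mathcal O(-S))$ over the stack of line bundles $L$ of degree $d$. It classifies extensions
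\[
0\to\mathcal O\to V\to L\to0
\]
with lines at $S$ transversal to $\mathcal O$. The map $\Y_m\to\B$ is smooth, because $H^1(L)=0$. The pullback of $\omega$ to $\Y_m$ comes from the base of this vector bundle.

The dual bundle has fibre $H^0(L\otimes\omega_X(S))$, and the complement of its zero section is the variety $X^{(m)}$. Pull $\Phi$ back to $\Y_m$, take the Fourier transform along the fibres, and restrict to this complement. After trivializing the positive line bundles involved, we obtain a generalized function $W_m$ on $X^{(m)}(F)$. We call it the \emph{Whittaker coefficient} of $\Phi$.

\begin{lemma}\label{lem:generic}
If $W_m=0$ for all large $m$, then $\Phi=0$.
\end{lemma}

\begin{proof}
If $W_m=0$, the pullback of $\Phi$ is constant along the fibres of $\Y_m$. It therefore comes from a generalized section of $|\omega|^{1/2}$ on the stack of line bundles $L$. At the split extension, the scalar automorphisms of $L$ act on $\omega$ with weight
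\[
\pm\bigl(\chi(L)-\chi(L^{-1}(-S))\bigr)=\pm(2d+|S|)\neq0.
\]
So this section is zero.

Every point of $\Omega$ lies in the image of $\Y_m(F)$ for arbitrarily large $m$. Indeed, a general section of a sufficiently positive twist of $V$ vanishes nowhere and is transversal to the given lines. We conclude by {\bf S.2}.
\end{proof}

Let $D_1\in X^{(m)}(F)$ contain a closed point $x$ of degree $e$. For $D$ near $D_1$, let $\xi_D\in F_x[z]$ be the monic polynomial which defines the part of $D$ near $x$. Below, $r$ tends to zero in $|F_x^\times|$.

\begin{lemma}\label{lem:tube}
Let $m\geq m_0+2e$, and let $h$ be a test function supported near $D_1$.
\begin{enumerate}
\item If $x\notin S$, then for each $y$ near $x$,
\[
\lim_{r\to0}r^{-1}W_m\bigl(h\one_{|\xi_D(y)|\leq r}\bigr)=a(y)\,W_{m-e}\bigl(c(y,\cdot)\,h(y+\cdot)\bigr).
\]
Here $c$ is positive and locally constant, and does not depend on $\Phi$ or $h$.
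\item If $x\in S$, then $W_m(h\one_{|\xi_D(x)|\leq r})=O(r\log(1/r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth chart of the stack of line bundles $L$, and lift $h$ to a test function $\tilde h(L,s)$ on the dual bundle, supported in a small ball. On this ball $s(y)/\xi_D(y)$ is an analytic unit, of constant absolute value. Choose a linear splitting $s=(s_0,s(y))$, where $s_0$ vanishes at $y$. For small $r$,
\[
\tilde h\,\one_{|s(y)|\leq r}=\tilde h(L,s_0)\,\one_{|s(y)|\leq r}.
\]
Let $(\epsilon,u)$ be the dual coordinates, with $u\in F_x$. Up to constants, the Fourier transform of this function is
\begin{equation}\label{eq:tube}
r\,\sigma(L,\epsilon)\,\one_{|u|\leq1/r},
\end{equation}
where $\sigma$ is the Fourier transform of $\tilde h(L,s_0)$.

For (1), the coordinate $\epsilon$ is the image in $\Y_{m-e}$, obtained by restricting the extension to $L(-y)$. Let $\Y'\to\Y_{m-e}$ be the bundle of modifications $V\subset V^+$ at $y$, with fibre $\mathbb P^1(F_y)$. The space $\Y_m$ is the part $u\neq\infty$, where $\mathcal O$ stays saturated in $V^+$.

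The element $T_y\sigma$ is the pushforward of the test section $\sigma|\theta|^{1/2}$ on $\Y'$. On $\Y_m$, this section differs from $\sigma(L,\epsilon)$ by the square root of the absolute value of an invertible regular function. Such a function on a vector bundle depends only on $L$, and we absorb it into $c$. All the units absorbed into $c$ depend analytically on $y$.

On the boundary $u=\infty$, the bundle $V^+$ is the pushout of $V$ along $\mathcal O\to\mathcal O(y)$. So the boundary maps to $\B$ through a linear surjection onto $\Y_{m-2e}$, and this map is smooth. Hence $(p^+,1/u)$ is smooth along the boundary. By {\bf S.3}, the region $|u|>1/r$ contributes $O(r)$ to $\Phi(T_y\sigma)$. The value of $\Phi$ on \eqref{eq:tube}, divided by $r$, therefore tends to $\Phi(T_y\sigma)=a(y)\Phi(\sigma)$. This is (1).

For (2), take $y=x$. Now $\epsilon$ forgets the line at $x$, and $u$ is the affine coordinate of that line. Let $\Y'$ be the $\mathbb P^1$-bundle of all lines in $V_x$. Both $\Y'$ and its boundary are smooth over $\B$, since $H^1(L(-x))=0$. Test sections restrict to half-densities on the projective lines, and $|du|^{1/2}=|w|^{-1}|dw|^{1/2}$ for $w=1/u$. By {\bf S.3}, every small shell $|w|=\mathrm{const}$ makes the same contribution to $\Phi$. There are $O(\log(1/r))$ such shells in \eqref{eq:tube}.
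\end{proof}

\begin{lemma}\label{lem:derivative}
Let $\nu$ be a distribution on a ball in a non-archimedean local field. Suppose that at each point $y$, the ball of radius $r$ about $y$ has mass $o(r)$. Then $\nu=0$.
\end{lemma}

\begin{proof}
If a ball has mass of absolute value at least $c>0$ times its volume, then so does one of its maximal proper sub-balls. Repeating this gives nested balls, whose common point violates the hypothesis.
\end{proof}

Let $x\notin S$ have degree $e$, and let $D$ be a divisor of degree $m-e\geq m_0+e$ which does not contain $x$. Near $(x,D)$, addition is an isomorphism from $X(F_x)\times X^{(m-e)}(F)$ to $X^{(m)}(F)$. In these coordinates,
\begin{equation}\label{eq:recursion}
W_m=c\,a(x)\,(1\otimes W_{m-e})\qquad\text{near }x+D,
\end{equation}
for a constant $c>0$. Indeed, pair the difference of the two sides with a test function in the second variable. By Lemma~\ref{lem:tube}(1), the resulting distribution satisfies the hypothesis of Lemma~\ref{lem:derivative}.

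\subsection{Proof of Theorem~\ref{thm:uniqueness}}
We may assume that the eigenspace is non-zero. By Lemma~\ref{lem:nonzero}, there is a closed point $x_0\notin S$, of degree $e_0$ say, such that $a\neq0$ on a small ball about $x_0$. Call a divisor \emph{auxiliary} if it is a sum of distinct points of this ball. Let $D$ be an effective divisor, and let $D'$ be auxiliary and disjoint from $D$. Repeated use of \eqref{eq:recursion} gives the following.
\begin{enumerate}
\item[(i)] If $\deg D\geq m_0+e_0$, then $W$ near $D+D'$ is a non-zero multiple of the pullback of $W$ near $D$.
\item[(ii)] If $D$ is reduced and disjoint from $S$, and $\deg D'\geq m_0+\deg D$, then $W$ near $D+D'$ is a multiple of the pullback of $W$ near $D'$.
\end{enumerate}
When both statements apply, $W$ near $D+D'$ is independent of both groups of variables. So $W$ is a constant function near $D$, and this constant is zero if $W$ vanishes near $D'$.

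Fix an auxiliary divisor $D_0$ of degree at least $m_0+e_0$. Then $\Phi\mapsto W(D_0)$ is a linear form on the eigenspace, and it suffices to prove that it is injective.

Suppose that $W(D_0)=0$. Applying (i) twice, we see that $W$ vanishes near every auxiliary divisor of large degree which is disjoint from $D_0$. Hence, for every $m\geq m_0+e_0$, the coefficient $W_m$ vanishes on the reduced divisors disjoint from $S$.

Suppose that $W_m\neq0$ for such an $m$. Choose $D_1$ in its support so that $D_1\cup S$ has as many geometric points as possible. If $D$ lies in the support and is close to $D_1$, then $D\cup S$ has exactly one point near each point of $D_1\cup S$. The divisor $D_1$ contains a closed point $x$ which either lies in $S$ or has multiplicity $n\geq2$.

By (i), we may add an auxiliary divisor to $D_1$ and assume that $m\geq m_0+2\deg x$. The new $D_1$ is still in the support, and the description of the support near $x$ is unchanged. Let $h$ be a test function supported close to $D_1$.

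If $x\in S$, then $\xi_D(x)=0$ on the support of $hW_m$. Lemma~\ref{lem:tube}(2) gives $W_m(h)=0$.

If $x\notin S$, let $b(D)\in F_x$ be the mean of the roots of $\xi_D$. On the support of $hW_m$ we have $\xi_D(y)=(y-b(D))^n$. Let $\nu$ be the image of $hW_m$ under $b$. By Lemma~\ref{lem:tube}(1), the ball of radius $r$ about any $y$ has $\nu$-mass $O(r^n)$. Lemma~\ref{lem:derivative} gives $\nu=0$, so again $W_m(h)=0$.

In both cases $D_1$ is not in the support, which is a contradiction. Thus $W_m=0$ for all large $m$, and $\Phi=0$ by Lemma~\ref{lem:generic}. \qed

\section{Examples: $\PGL_n$}\label{sec:examples}

We return to the setting of Theorem~\ref{thm:existence}, with $G=\PGL_n$, $n$ prime to $q$, and $g\geq2$. Let $\ell\geq2$.

Let $\E_0$ be a bundle on $X_k$ with trivial automorphism group scheme. It has $q^{(\ell-2)\dim\B}$ lifts to $\oo_{\ell-1}$, and the lifts of each of these to $\oo_\ell$ form a torsor under $H^1(\ad\E_0)$. By Serre duality, the characters of this group are indexed by the Higgs fields $\eta\in H^0(\ad\E_0\otimes\omega_{X_k})$. They play the part of the characters $\varphi_x$ of the last congruence subgroup in \cite{PS}.

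A constant term averages over the image of $H^1(\mathfrak n)$, where $\mathfrak n\subset\ad\E_0$ is the nilradical of a parabolic reduction. It kills the character $\eta$ unless $\eta$ preserves that reduction. So the character is cuspidal exactly when the characteristic polynomial of $\eta$ is irreducible over $k(X)$.

Let $h$ be the number of pairs $(\E_0,\eta)$ with these properties. For $f\in C_\ell^{\rm cusp}$, the form $\Phi_f$ vanishes on $E_\kappa(C_{\ell-1})$. Theorem~\ref{thm:existence} therefore gives the following.

\begin{corollary}
For every $\kappa\in\mathbb C$ and $\ell\geq2$,
\[
\dim E_\kappa(C_\ell)/E_\kappa(C_{\ell-1})\geq h\,q^{(\ell-2)(n^2-1)(g-1)}.
\]
\end{corollary}

We do not know whether Theorem~\ref{thm:uniqueness} holds for $n\geq3$. Iterating the Fourier transform then requires pulling $\Phi$ back along maps which are not smooth, and our argument does not cover this.

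\end{document}
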